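\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\KK}{\mathbb K}
\newcommand{\WW}{\mathbb W}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\newcommand{\pa}[1]{\langle #1\rangle}

\begin{document}

\title{The cycle classes of affine Deligne-Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an unramified semisimple group over a non-archimedean local
field. Each top-dimensional irreducible component of the affine
Deligne-Lusztig variety $X_\mu(b\sigma)$ gives a cycle on the stack of
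local shtukas bounded by $\mu$. The intersection cohomology of this
stack is the representation $V_\mu$ of the dual group. We prove, for
all $\mu$ and $b$, that the classes of these cycles form a basis of the
weight space $V_\mu(\lambda_b)$. So the equality conjectured by Chen
and Zhu comes from a cycle class isomorphism, and Rapoport's dimension
formula records the cohomological degree of a weight space. More
generally, the filtration of $V_\mu$ by supports on Newton strata is
its filtration by weights. We also prove that the determinant line
bundle has positive degree on every irreducible closed substack of the
stack of local shtukas.
\end{abstract}

\section{Introduction}\label{Intro}

Fix a non-archimedean local field $F$, of either characteristic, with
uniformizer $\pi$ and residue field $\mathbb F_q$ of characteristic
$p$. Write $L$ for the completed maximal unramified extension, $k$ for
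its residue field and $\sigma$ for its Frobenius. Let $G$ be a
semisimple group scheme over $\cO_F$, not necessarily split, with a
maximal torus $T$ inside a Borel subgroup $B$. Let $\rho$ be the
half-sum of the positive roots. Put $K=G(\cO_L)$, and let $I\subset K$
be the Iwahori subgroup given by $B$. We regard $K$, $G(L)$ and
$\Gr=G(L)/K$ as perfect ind-schemes over $k$ \cite{Z1,BS}. Cohomology
has coefficients in $\bar{\mathbb Q}_\ell$, with $\ell\ne p$.

For $b\in G(L)$ and a dominant $\mu\in X_*(T)$, the affine
Deligne-Lusztig variety is
\[
X_\mu(b\sigma)=\{xK\in \Gr : x^{-1}b\sigma(x)\in K\pi^\mu K\}.
\]
The $\sigma$-centralizer $J_b$ of $b$ acts on it. The
$\sigma$-conjugacy class $[b]$ is determined by the dominant Newton
point $\nu(b)$ and the Kottwitz invariant $\kappa(b)\in\pi_1(G)_\sigma$.
We put
\[
Z_b=\{g\in G(L):\kappa(g)=\kappa(b),\ \nu(g)\le\nu(b)\}.
\]
Let $\hat G\supset\hat T$ be the dual group and dual torus, and let
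$V_\mu$ be the irreducible representation of $\hat G$ of highest weight
$\mu$. The characters of $\hat S=\hat T^\sigma$ are the elements
$\chi\in X_*(T)_\sigma$, and $V(\chi)$ denotes the $\chi$-weight space
of a representation $V$. Let $P_b$ be the set of $\chi\in X_*(T)_\sigma$
that map to $\kappa(b)$ and satisfy
$\pa{\omega,\chi}\le\pa{\omega,\nu(b)}$ for every $\sigma$-invariant
dominant weight $\omega$ of $G$. This set has a greatest element
$\lambda_b$, and it consists of the elements obtained from $\lambda_b$
by subtracting simple coroots \cite{Ch,HaV}.

Rapoport \cite{Ra} asked for the dimension of $X_\mu(b\sigma)$. Reuman
\cite{Re} found the value $\pa{\mu,\rho}$ for $b=1$ and $G=SL_2$,
$SL_3$, $Sp_4$. It is now known \cite{GHKR,Vi,Ha,Z1} that a non-empty
$X_\mu(b\sigma)$ satisfies
\begin{equation}\label{dim}
\dim X_\mu(b\sigma)=\pa{\rho,\mu+\lambda_b}-\pa{2\rho,\nu(b)} .
\end{equation}
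Let $\Sigma_\mu(b)$ be its set of top-dimensional irreducible
components. Chen and Zhu conjectured that
\begin{equation}\label{count}
\#\,J_b\backslash\Sigma_\mu(b)=\dim V_\mu(\lambda_b).
\end{equation}
After work of Xiao and Zhu \cite{XZ} and of Hamacher and Viehmann
\cite{HaV}, this was proved by Zhou and Zhu \cite{ZZ} using twisted
orbital integrals, and by Nie \cite{Ni} using a bijection with
Mirkovi\'c-Vilonen cycles.

These results count the components, but they do not give their cycle
classes. Xiao and Zhu \cite{XZ} obtained the classes when $b$ is basic
and $[b]$ meets $T(L)$, and this is the local input to their work on
the Tate conjecture. Their correspondences start from a stack of
shtukas of central type, which contains no other kind of $b$. Here we
treat every $b$.

Let $\cS_\mu$ be the closure of $K\pi^\mu K$, with $K$ acting by
$\sigma$-conjugation. The quotient $[\cS_\mu/K]$ is the stack of local
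shtukas bounded by $\mu$. In Section~\ref{GM} we identify its
intersection cohomology with $V_\mu$. For $Y\in\Sigma_\mu(b)$, let $C_Y$
be the closure of $\{x^{-1}b\sigma(x):xK\in Y\}$. It depends only on the
$J_b$-orbit of $Y$, and it has a class $\cl(Y)\in V_\mu$
(Section~\ref{App}). As usual on perfect schemes, cycle classes are
defined up to a power of $p$.

\begin{theorem}\label{basis}
For all $\mu$ and $b$ with $X_\mu(b\sigma)\neq\emptyset$, the classes
$\cl(Y)$, for $Y\in J_b\backslash\Sigma_\mu(b)$, lie in
$V_\mu(\lambda_b)$ and form a basis of it.
\end{theorem}

For example, when $G$ is split and $b=1$, the components of dimension
$\pa{\mu,\rho}$ give a basis of the zero weight space. The theorem comes
from the lowest degree of the following result, which concerns all
degrees.

\begin{theorem}\label{filtration}
A class in the intersection cohomology $V_\mu$ of $[\cS_\mu/K]$
vanishes on the complement of the closed Newton stratum $Z_b$ if and
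only if it lies in $\bigoplus_{\chi\in P_b}V_\mu(\chi)$.
\end{theorem}

In Section~\ref{Weights} we show that the classes supported on $Z_b$
form a sum of weight spaces, for a set of weights that is independent
of $\mu$. In Section~\ref{Upper} we show that these weights lie in
$P_b$. It then remains to find a single non-zero class. In
Section~\ref{Pos} we prove the following stronger fact. Here $\cL$ is
the determinant line bundle of a faithful representation of $G$, and
$\tau\in\cS_\mu$ represents an element of length zero in the extended
affine Weyl group.

\begin{theorem}\label{positive}
Let $[C/K]$ be an irreducible closed substack of $[\cS_\mu/K]$, of
dimension $d$. Then $c_1(\cL)^d\cap[C]$ is a positive rational multiple
of the class of the orbit of $\tau$ in Borel-Moore homology, and the
latter class is non-zero.
\end{theorem}

The proof is local. It does not use a proper moduli space mapping to
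$[\cS_\mu/K]$, and so it applies to every $G$ and $\mu$.
Theorems~\ref{basis} and~\ref{filtration} are deduced in
Section~\ref{App}. Section~\ref{Related} gives consequences for
families of shtukas and for the reduction modulo $p$ of Shimura
varieties.

\section{General Methodology}\label{GM}

Throughout, $\cS$ denotes a finite union of sets $\cS_\mu$. Unless we
say otherwise, $K$ and its subgroups act on $\cS$ by
$h\cdot g=hg\sigma(h)^{-1}$, and $O_g$ is the $K$-orbit of $g$. Let
$K_n$ be the $n$-th congruence subgroup. Besides \eqref{dim} and
\eqref{count}, we use four known facts.

\begin{enumerate}
\item[(A)] For $n$ large in terms of $\cS$, we have $gK_n\subset O_g$
for every geometric point $g$ of $\cS$ (\cite[Theorem 10.1]{HV1},
\cite[Appendix]{He2}). So a $K$-stable subset $C$ comes from the
finite-dimensional scheme $\cS/K_n$. We put
$d(C)=\dim C/K_n-\dim K/K_n$, and call this the dimension of $[C/K]$.
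For instance $d(\cS_\mu)=\pa{2\rho,\mu}$.

\item[(B)] We have $d(O_g)=\pa{2\rho,\nu(g)}$. The $J_b$-orbits of
irreducible components $Y$ of $X_\mu(b\sigma)$ correspond bijectively
to the irreducible components of $K\pi^\mu K\cap[b]$, and
$d(C_Y)=\dim Y+\pa{2\rho,\nu(b)}$ (\cite{HV2,VW,HaV}, and \cite{Ta} in
mixed characteristic).

\item[(C)] The Newton point does not increase under specialization
\cite{RR}. If $b'\in Z_b$ then $\lambda_{b'}\le\lambda_b$, with
equality only when $[b']=[b]$ \cite{Ch}.

\item[(D)] Every class $[b]$ contains a representative $w$ of an
element of the extended affine Weyl group such that $IwI$ is a single
$I$-orbit. The basic classes, which are those with $\nu=0$, are
represented by the elements of length zero \cite{He1}.
\end{enumerate}

Equivariant cohomology of $\cS$ is computed on $\cS/K_n$, for a
finite-dimensional quotient of $K$. The transition maps are bundles of
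affine spaces, so the choices do not matter. Products of two sets $\cS$
are treated in the same way.

For a representation $V$ of $\hat G$, let $\IC_V$ be the corresponding
perverse sheaf on $\Gr$, normalized to be pure of weight $0$. We pull it
back, without shift, to a set $\cS$ containing its support. We use the
following part of the geometric Satake equivalence
(\cite[\S2.3]{Z1}, \cite[\S5.2]{Z2}). Let $A=H^*(BG)$, with augmentation
ideal $A_+$, and let $\tilde H(V)=H^*_{K\times K}(\cS,\IC_V)$ for the
action by left and right translation. Then the two actions of $A$ on
$\tilde H(V)$ coincide, $\tilde H(V)$ is free over $A$, and
\[
\tilde H(V)/A_+\tilde H(V)=H^*(\Gr,\IC_V)=V .
\]
The tensor structure on this functor is induced by the cup product of
classes pulled back from the two factors of a convolution. We relabel
weights by the longest Weyl group element, so that $V(\chi)$ lies in
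degree $-\pa{2\rho,\chi}$. The highest weight line of $V_\mu$ then lies
in the lowest degree. It restricts isomorphically to the stalk at each
point of $K\pi^\mu K$.

\begin{lemma}\label{total}
Pull-back from $\tilde H(V)$ identifies $H_K^*(\cS,\IC_V)$ with $V$.
\end{lemma}

\begin{proof}
The map $[\cS/K]\to[K\backslash\cS/K]$ is a base change of the graph of
$\sigma$ on $BK$. Let $f_1,f_2,\dots$ be homogeneous generators of the
polynomial ring $A$. The Eilenberg-Moore spectral sequence begins with
the Koszul homology of $\tilde H(V)$ for the elements
$f_i-\sigma^*f_i$. The eigenvalues of $\sigma^*$ on $A$ in degree $2j$
have absolute value $q^j$, so these elements are again polynomial
generators of $A$. Since $\tilde H(V)$ is free over $A$, the only
homology is $\tilde H(V)/A_+\tilde H(V)$.
\end{proof}

Call $Z\subset G(L)$ a \emph{closed Newton set} if it is a union of
$\sigma$-conjugacy classes and meets each $\cS$ in a closed subset. For
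such a $Z$ we put
\[
V_Z=\operatorname{im}\bigl(H^*_{K,Z}(\cS,\IC_V)\to H^*_K(\cS,\IC_V)=V\bigr),
\]
where the subscript $Z$ means cohomology with supports in $Z$. This is
the space of classes that vanish outside $Z$. Theorem~\ref{filtration}
computes it for $Z=Z_b$.

We will twice need to extend a class while controlling its support. Let
$\mathcal F$ be an equivariant complex on a variety $X$, pure of weight
$0$, and let $Z\subset X$ be closed and invariant. The equivariant
group $H^j_Z(X,\mathcal F)$ has weights $\ge j$ \cite[5.1.14]{BBD}. We
call its elements of weight $j$ \emph{pure}.

\begin{lemma}\label{extend}
If $U\subset X$ is open and invariant, then every pure class in
$H^j_{Z\cap U}(U,\mathcal F)$ extends to a pure class in
$H^j_Z(X,\mathcal F)$.
\end{lemma}

\begin{proof}
The obstruction lies in $H^{j+1}_{Z\setminus U}(X,\mathcal F)$, which
has weights $\ge j+1$.
\end{proof}

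The degree $j$ part of $V$ has weight $j$. So every homogeneous element
of $V_Z$ is the image of a pure class.

\section{Supports and weight spaces}\label{Weights}

\begin{prop}\label{weights}
Let $Z$ be a closed Newton set. There is a subset
$\Xi_Z\subset X_*(T)_\sigma$ such that
$V_Z=\bigoplus_{\chi\in\Xi_Z}V(\chi)$ for every representation $V$. The
set $\Xi_Z$ is stable under subtracting simple coroots.
\end{prop}

The proof uses partial Frobenius maps, in the way that they are used to
define the $S$-operators of V.~Lafforgue \cite{La} and of Xiao and Zhu
\cite{XZ}. Assembling such operators into an action of functions on the
dual group is an idea of Drinfeld; see \cite{LZ}.

\begin{proof}
A map of representations comes from a map of sheaves. So $V\mapsto V_Z$
is an additive subfunctor of the forgetful functor. We extend it to
direct limits of representations.

We first find an extra symmetry. Let $K\times K$ act on
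$\cS\times\cS$ by
\begin{equation}\label{twolegs}
(h_0,h_1)\cdot(g_1,g_2)=(h_0g_1h_1^{-1},\,h_1g_2\sigma(h_0)^{-1}).
\end{equation}
On the quotient, multiplication is the proper map that defines
convolution. Hence the equivariant cohomology of
$\IC_{V_1}\boxtimes\IC_{V_2}$ is $V_1\otimes V_2$, and
$(V_1\otimes V_2)_Z$ consists of the classes supported on
$\{g_1g_2\in Z\}$. The partial Frobenius
$\Phi(g_1,g_2)=(g_2,\sigma(g_1))$ is equivariant with respect to
$(h_0,h_1)\mapsto(h_1,\sigma(h_0))$. It preserves this support
condition, because $g_2\sigma(g_1)$ is $\sigma$-conjugate to $g_1g_2$.

Suppose that $V_1$ is a representation of
$\hat G\rtimes\langle\sigma\rangle$, where $\sigma$ is taken of finite
order. Then $\IC_{V_1}$ is defined over $\mathbb F_q$. Frobenius acts on
its cohomology by an element $\gamma\in\hat T\sigma^{\pm1}$ that is
independent of $V_1$, and some power of $\gamma$ is a positive power of
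$(2\rho)(q^{-1})$ \cite[Appendix]{Z3}. In particular $\gamma$ is
semisimple, and its centralizer in $\hat G$ is $\hat S$. The
description of the tensor structure by cup products gives
$\Phi^*(v_2\otimes v_1)=\pm\gamma v_1\otimes v_2$. The sign depends
only on the parities of the degrees, and these are constant on
irreducible summands. Since interchanging the factors is a map of
representations, we conclude that
\begin{equation}\label{gamma}
(V_1\otimes V_2)_Z\ \text{ is stable under }\ \gamma\otimes1 .
\end{equation}

Now let $\hat G$ act on $\cO(\hat G)$ by left translation. For $v\in V$
and $\xi\in V^*$ put $f_{\xi,v}(x)=\xi(x^{-1}v)$. The maps
$v\mapsto f_{\xi,v}$ embed $V$ as a direct summand of a sum of copies
of $\cO(\hat G)$. So $v\in V_Z$ if and only if every $f_{\xi,v}$ lies in
$\cO(\hat G)_Z$.

Take $v\in V_Z$, and dual bases $u_i$, $u_i^*$ of $V_1$, $V_1^*$. By
functoriality and \eqref{gamma}, the vector
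$\sum_i\gamma u_i\otimes u_i^*\otimes v$ lies in
$(V_1\otimes V_1^*\otimes V)_Z$. Its matrix coefficients are the
functions
\[
x\longmapsto \xi_1(x^{-1}\gamma x\,u)\,f_{\x i,v}(x),
\qquad u\in V_1,\ \xi_1\in V_1^* .
\]
The conjugacy class of $\gamma$ is closed, so the first factors span
$\cO(\hat S\backslash\hat G)$ as $V_1$ varies. Therefore
$\cO(\hat G)_Z$ is an $\cO(\hat S\backslash\hat G)$-submodule of
$\cO(\hat G)$. By functoriality it is also stable under right
translation. Such submodules are equivariant subsheaves on
$\hat S\backslash\hat G$, so they correspond to subrepresentations of
the fibre $\cO(\hat S)$. This fibre contains each character once. Thus
$\cO(\hat G)_Z$ is a sum of weight spaces for the left action, and the
first assertion follows.

For the second, let $\cL$ be the ample line bundle on $\Gr$ defined in
Section~\ref{Pos}. The operator $c_1(\cL)$ preserves $V_Z$. It is
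additive under convolution, so it lies in the Lie algebra of $\hat G$.
It has degree $2$, so it is a combination of the negative simple root
vectors. By hard Lefschetz it is a regular nilpotent element, so all
the coefficients are non-zero. Let $\chi\in\Xi_Z$, and lift it to
$\lambda-\lambda'$ with $\lambda,\lambda'$ regular dominant. Apply
$c_1(\cL)$ to the product of the highest and lowest weight vectors in
$V_\lambda\otimes V_{\lambda'}^*$. The result has a non-zero component
of weight $\chi-\alpha^\vee$ for every simple coroot $\alpha^\vee$. So
$\chi-\alpha^\vee\in\Xi_Z$.
\end{proof}

\section{An upper bound for the weights}\label{Upper}

\begin{prop}\label{upper}
We have $\Xi_{Z_b}\subset P_b$.
\end{prop}

The inequalities to be proved are easy for dominant weights. To reach
that case we degenerate the Newton condition to a condition on one
matrix coefficient, and then multiply by a very regular translation.

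\begin{proof}
If $\chi\in\Xi_{Z_b}$ and $V_\mu(\chi)\ne0$, then $\cS_\mu$ meets
$Z_b$. So $\chi$ maps to $\kappa(b)$. Fix a $\sigma$-invariant dominant
weight $\omega$. For $m\in\mathbb Q$ consider the closed Newton set
\[
Z(m)=\{g:\pa{\omega,\nu(g)}\le m\}.
\]
It suffices to show that $\pa{\omega,\chi}\le m$ for all
$\chi\in\Xi_{Z(m)}$. Choose a lift of $\chi$ to $X_*(T)$, a
representation $V$ and a non-zero $\hat T$-weight vector $v\in V$ of
that weight. Then $v\in V_{Z(m)}$.

Let $E_\omega$ be a Weyl module over $\cO_F$ of lowest weight
$-\omega$. Let $e$ be the projection onto its lowest weight line, and
let $\Delta(g)$ be the diagonal matrix coefficient of $g$ on that line.
We have $g\in Z(m)$ if and only if all slopes of $g\sigma$ on
$E_\omega\otimes L$ are $\ge-m$. Put
\[
D=\{g\in\cS:\val_\pi\Delta(g)\ge-m\}.
\]
We embed $T(k)$ in $K$ by Teichm\"uller representatives, and work
$T$-equivariantly.

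\emph{Step 1. The class $v\in H^*_T(\cS,\IC_V)$ is the image of a pure
class supported on $D$.}
Choose a regular dominant $\sigma$-invariant cocharacter $\eta$, and
put
\[
\tilde Z=\{(g,z):z\ne0,\ g\,\eta([z])\in Z(m)\}\ \cup\ (D\times\{0\})
\ \subset\ \cS\times\mathbb A^1 .
\]
This set is $T$-stable, and we claim that it is closed. The operator
$e(z)=[z]^{\pa{\omega,\eta}}\eta([z])$ on $E_\omega$ is defined for all
$z\in\mathbb A^1$, and $e(0)=e$. For $z\neq 0$ the scalar factor is a
unit, so it does not affect slopes. Consider a point $(g,z)$ over a
perfect valuation ring, with generic point in the first part of
$\tilde Z$ and with $z=0$ at the special point. At the generic point,
the entries of $(g\,e(z)\sigma)^n$ have $\pi$-adic valuation at least
$-nm-O(1)$. The same is then true at the special point. There the
diagonal entry on the lowest weight line is
$\Delta(g)\,\sigma\Delta(g)\cdots\sigma^{n-1}\Delta(g)$. Letting $n$
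grow gives $\val_\pi\Delta(g)\ge-m$, which proves the claim.

Take a pure class supported on $Z(m)$ with image $v$. Pull it back
along the map $(g,z)\mapsto g\,\eta([z])$ from $\cS\times\mathbb G_m$
to $\cS$. This map is $T$-equivariant and commutes with projection to
$\Gr$. By Lemma~\ref{extend} the result extends to a pure class on
$\cS\times\mathbb A^1$ supported on $\tilde Z$. Its image in
$H^*_T(\cS\times\mathbb A^1,\IC_V)=H_T^*(\cS,\IC_V)$ is $v$, as one
sees at $z=1$. Restriction to $z=0$ gives the required class.

\emph{Step 2. If $\lambda$ is dominant, $\sigma$-invariant and
sufficiently regular, then $D\pi^\lambda\subset Z(m')$, where
$m'=m+\pa{\omega,\lambda}$.}
Split $E_\omega$ into its lowest weight line and the sum of the other
weight spaces. For $g\in D$, the blocks of
$\pi^{\pa{\omega,\lambda}}g\pi^\lambda$ have valuations at least
\[
\begin{pmatrix}-m&N-c\\-c&N-c\end{pmatrix}.
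\]
Here $c$ depends only on $\cS$ and $\omega$, and $N$ is the least value
of a simple root on $\lambda$. For large $N$, conjugation by a fixed
matrix $\operatorname{diag}(1,\pi^{a})$ makes all four bounds $\ge-m$.
So all slopes of $g\pi^\lambda\sigma$ are $\ge-m'$.

\emph{Step 3. We have $\chi+\lambda\in\Xi_{Z(m')}$.}
Consider the open subset $U=\cS\times K\pi^\lambda K$ of
$\cS\times\cS_\lambda$, with the action \eqref{twolegs}. The action on
$K\pi^\lambda K$ is transitive. As $\lambda$ is regular, the stabilizer
of $\pi^\lambda$ is the semidirect product of
$\{(t,\sigma(t)):t\in T\}$ with a connected pro-unipotent group. So, up
to the shift in $\IC_{V_\lambda}$, the equivariant cohomology of $U$ is
$H^*_T(\cS,\IC_V)$, and likewise with supports.

By Steps 1 and 2, we have a pure class on $U$ that is supported on
$\{g_1g_2\in Z(m')\}$ and has image $v$. Extend it to
$\cS\times\cS_\lambda$ by Lemma~\ref{extend}. We obtain an element of
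$(V\otimes V_\lambda)_{Z(m')}$, which we write as
\[
v'\otimes v_\lambda+\sum_iv_i\otimes u_i .
\]
Here $v_\lambda$ is the fundamental class, which is a highest weight
vector, and the $u_i$ have larger degree. The space $[\cS/T]$ is a flag
bundle over $[\cS/K]$, up to affine spaces. So the quotient of
$H^*_T(\cS,\IC_V)$ by the action of $H^{>0}(BT)$ is $V$. Equivariant
lifts of the $u_i$ restrict at $\pi^\lambda$ to elements of
$H^{>0}(BT)$. Restricting to $U$ and passing to the quotient therefore
gives $v'=v$. So our element has a non-zero component of weight
$\chi+\lambda$, and Proposition~\ref{weights} applies.

Finally, take $\lambda$ so large that $\mu'=\chi+\lambda$ is dominant.
By Step 3 and Proposition~\ref{weights}, the highest weight line of
$V_{\mu'}$ is supported on $Z(m')$. It has non-zero stalk at
$\pi^{\mu'}$, so $\pi^{\mu'}\in Z(m')$. This says that
$\pa{\omega,\chi+\lambda}\le m+\pa{\omega,\lambda}$.
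\end{proof}

\section{Positivity}\label{Pos}

We prove Theorem~\ref{positive} by constructing, on each $C$ with
$d(C)>0$, an invariant section of a power of $\cL$ that vanishes
somewhere. These sections play the role that the Hasse invariants of
\cite{GK} play on Ekedahl-Oort strata.

For a perfect $k$-algebra $R$, let $\WW(R)$ be the ring of
$\cO_F$-Witt vectors. It is $R[[\pi]]$ in equal characteristic. An
element of $\WW(R)[1/\pi]$ has an expansion $\sum[c_i]\pi^i$, and we
call the $c_i$ its \emph{coefficients}. For two lattices $M,M'$ in a
free $\WW(R)[1/\pi]$-module there is a determinant line $\det(M|M')$
over $R$. It satisfies
$\det(M|M')\otimes\det(M'|M'')=\det(M|M'')$. When $M'\subset M$ and
$M/M'$ is filtered by projective $R$-modules, it is the product of
their determinants. See \cite{BS} for mixed characteristic. We ignore
signs in these identifications.

Fix a faithful representation $E$ of $G$ over $\cO_F$. It has trivial
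determinant. For $g\in G(\WW(R)[1/\pi])$ put $\Lambda=E\otimes\WW(R)$
and $\cL_g=\det(\Lambda|g\Lambda)$. This is an equivariant line bundle,
and it is ample on $\Gr$ \cite{BS}. For $a\ge1$ we have
\begin{equation}\label{iterate}
\det(\Lambda|(g\sigma)^a\Lambda)=\cL_g^{\,1+q+\dots+q^{a-1}} .
\end{equation}

From now on $R\supset k$ is a rank one valuation ring with algebraically
closed fraction field $\KK$ and valuation $\ord$. Such rings realize all
specializations in $\cS/K_n$, and $R$-points of $\cS/K_n$ lift to
$\cS$.

\begin{lemma}\label{integral}
Let $N_R$ be a finite free $\WW(R)[1/\pi]$-module with a
$\sigma^a$-linear bijection $\varphi$, and let $N$ be its extension to
$\KK$. Suppose that the slopes of $\varphi$ on $N$ are all at least the
integer $r$. If a linear form $f$ on $N$ satisfies
$f(\varphi u)=\pi^r\sigma^af(u)$, then
$f(N_R)\subset\WW(R)[1/\pi]$.
\end{lemma}

\begin{proof}
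Choose a $\WW(R)$-lattice $M\subset N_R$. By the assumption on slopes,
there is a $c$ with $\pi^{-nr}\varphi^nM\subset\pi^{-c}M$ for all $n$.
So for $u\in M$,
\[
\sigma^{an}f(u)=f(\pi^{-nr}\varphi^nu)\in\pi^{-c}f(M).
\]
Since $M$ is finitely generated, for each $i$ the coefficients of
$\pi^i$ in elements of $\pi^{-c}f(M)$ have $\ord$ bounded below. But
$\sigma^{an}$ multiplies the $\ord$ of each coefficient by $q^{an}$. So
the coefficients of $f(u)$ lie in $R$.
\end{proof}

Let $H_*(\cS_\mu)$ be the $K$-equivariant Borel-Moore homology, graded
so that $[C]$ has degree $2d(C)$.

\begin{lemma}\label{points}
The space $H_0(\cS_\mu)$ is a line spanned by $[O_\tau]$. For every
basic $g\in\cS_\mu(k)$, the orbit $O_g$ is closed, and $[O_g]$ is a
positive multiple of $[O_\tau]$.
\end{lemma}

\begin{proof}
By Lang's theorem for tori, each $[IwI/I]$ has the cohomology of a
point. It is smooth of dimension equal to the length of $w$. So the
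$I$-equivariant homology of $\cS_\mu$ has the closures of the $IwI$ as
a basis. It vanishes in negative degrees, and in degree $0$ it is
spanned by $I\tau I$. By the formula for the homology of a flag bundle,
push-forward along $[\cS_\mu/I]\to[\cS_\mu/K]$ is an isomorphism in
degree $0$. By (D) it sends $[I\tau I]$ to a multiple of $[O_\tau]$.
This proves the first statement. It also shows that we may enlarge
$\cS_\mu$ within its connected component of $G(L)$.

Write $g=x^{-1}\tau\sigma(x)$. The class of $x$ in $\pi_1(G)$ is
$\sigma$-invariant, and $J_\tau$ maps onto $\pi_1(G)^\sigma$. So we may
assume that $x$ is in the neutral component. After changing $g$ within
$O_g$, we may then assume that $x$ is a product of elements of root
groups. Scaling these gives a family $g(z)$ of basic elements, for
$z\in\mathbb A^1$, with $g(0)=\tau$ and $g(1)=g$. We may assume that it
lies in $\cS_\mu$. The set
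\[
\Omega=\{(z,g'):g'\in O_{g(z)}\}\subset\mathbb A^1\times\cS_\mu
\]
is irreducible and constructible. To see that it is closed, take an
$R$-point $(z,g')$ with $g'=h\,g(z)\sigma(h)^{-1}$ for some
$h\in K(\KK)$. Then $h$ is fixed by the operator
$u\mapsto g'\sigma(u)g(z)^{-1}$ on the endomorphisms of
$E\otimes\WW(\KK)[1/\pi]$. This operator is defined over $R$, and all
its slopes are $0$. Lemma~\ref{integral}, applied to the dual, shows
that $h\in K(R)$. So $\Omega$ is closed. Its divisors over $0$ and $1$
have the same class, and they are positive multiples of $O_\tau$ and
$O_g$.
\end{proof}

\begin{lemma}\label{meets}
Every non-empty closed $K$-stable subset $C\subset\cS_\mu$ contains a
basic $k$-point.
\end{lemma}

\begin{proof}
Take $g\in C(k)$ and write $g=x^{-1}w\sigma(x)$ with $w$ as in (D). The
closure of $IwI$ contains an element of length zero. So there is an
$R$-point $w_R$ with basic special point, whose generic point is
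$hw\sigma(h)^{-1}$ for some $h\in I(\KK)$. Since $\Gr$ is ind-proper,
$hxK$ extends to an $R$-point $x_RK$. The $R$-point
$x_R^{-1}w_R\sigma(x_R)$ has generic point in $O_g$ and basic special
point. So the basic locus in $C$ is non-empty. It is closed, so it has
a $k$-point.
\end{proof}

We now construct the sections. Let $g$ be a point over an algebraically
closed field $\KK$. Put $\Lambda=E\otimes\WW(\KK)$ and
$N=\Lambda[1/\pi]$. Choose $a$ such that $\varphi=(g\sigma)^a$ has
integral slopes, and put $Q=q^a$. A \emph{horizontal basis} of $N$ is a
basis $\mathbf e=(e_1,\dots,e_m)$ with $\varphi e_j=\pi^{r_j}e_j$ and
$r_1\le\dots\le r_m$. Such bases exist by the Dieudonn\'e-Manin theorem.

Order the monomials $\pi^ie_j$ lexicographically by $(r_j,i,j)$. Every
non-zero vector then has a smallest, or \emph{leading}, monomial, and a
leading coefficient in $\KK^\times$. For lattices $M'\subset M$,
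leading monomials give a filtration of $M/M'$. Its non-zero graded
pieces are identified with $\KK$ by leading coefficients. This defines
a generator
\[
\epsilon(M|M')\in\det(M|M').
\]
It is multiplicative, so it extends to all pairs of lattices. It
commutes with $\pi$ and with $\varphi$, because both preserve the order
of monomials. We put $s_{\mathbf e}=\epsilon(\Lambda|\varphi\Lambda)$.

Only finitely many $s_{\mathbf e}$ arise as $\mathbf e$ varies. Indeed,
$s_{\mathbf e}$ is a product of contributions from the graded pieces of
the filtration of $N$ by slopes. In the piece of slope $r$, place the
graded pieces of $\Lambda$ and $\varphi\Lambda$ between two fixed
lattices $\Gamma^-\subset\Gamma^+$ spanned by solutions of
$\varphi u=\pi^ru$. The contribution depends only on the flag induced
on $\Gamma^+/\Gamma^-$ and on the generators of its graded pieces.
These are rational over $\mathbb F_Q$, so there are finitely many
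possibilities.

Suppose now that $g$ is an $R$-point, and put
$N_R=E\otimes\WW(R)[1/\pi]$. Since the Grassmannian is ind-proper, each
lattice $M\subset N$ extends to the $\WW(R)$-lattice $M_R=M\cap N_R$.
So each line $\det(M|M')$ has an $R$-structure, and hence a valuation
$\ord$. This valuation is additive in products, and $\varphi$
multiplies it by $Q$. Let
\[
\ell_{\mathbf e}:\Lambda\to\KK
\]
be the coefficient at the smallest monomial that occurs as a leading
monomial in $\Lambda$. That monomial has slope $r_1$. So by
Lemma~\ref{integral} we have $\ell_{\mathbf e}(\Lambda_R)=cR$ for some
non-zero $c\in R$.

\begin{lemma}\label{estimate}
We have $\ord s_{\mathbf e}\ge(Q-1)\ord c\ge0$.
\end{lemma}

The idea is that $\ord s_{\mathbf e}$ grows exponentially under
iteration of $\varphi$, while the possible denominators grow only
polynomially. The coordinates used below are an explicit form of
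de~Jong's reverse slope filtration \cite{dJ}.

\begin{proof}
Let $f_1,\dots,f_m$ be the basis dual to $\mathbf e$. For a slope $r$,
let $F_r=f_1\wedge\dots\wedge f_l$ be the product of the $f_i$ with
$r_i<r$. For $r_j=r$, the forms $F_r$ and $F_r\wedge f_j$ have the
least possible slope on $\bigwedge^lN$ and $\bigwedge^{l+1}N$. By
Lemma~\ref{integral} they are defined over $\WW(R)[1/\pi]$. Choose
$y_r\in\bigwedge^lN_R$ with $F_r(y_r)\ne0$, and put
\[
x_j(u)=\frac{(F_r\wedge f_j)(y_r\wedge u)}{F_r(y_r)} .
\]
Then $x_j-f_j$ is a linear combination of $f_1,\dots,f_l$. So the $x_j$
are coordinates on $N$, and they give the same leading monomials and
leading coefficients as the $f_j$. Let $\Gamma$ be the lattice on which
all $x_j$ take values in $\WW(\KK)$.

Expand $1/F_r(y_r)$ as a geometric series, starting from its first
non-zero term. Modulo $\pi^n$, its denominators are powers of a fixed
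element of $R$, with exponent $O(n)$. Consequently
\begin{equation}\label{growth}
\begin{gathered}
\text{if }u\in N_R\cap\pi^{-n}\Gamma\text{ and }i<n,\text{ then}\\
\text{the coefficient of }\pi^i\text{ in }x_j(u)\text{ has }
\ord\ge-O(n).
\end{gathered}
\end{equation}
Here and below the constants depend only on $g$, $\mathbf e$ and the
$y_r$.

Let $M$ be any lattice with $\pi^n\Gamma\subset M\subset\pi^{-n}\Gamma$.
Leading monomials give a chain of lattices from $M$ to $\pi^n\Gamma$
with at most $2nm$ steps. Each step $M'/M''$ is identified with $\KK$
by one of the coefficients in \eqref{growth}. Applying \eqref{growth}
to a generator of $M'_R/M''_R$ gives $\ord\epsilon(M'|M'')\le O(n)$.
Adding up, we get $\ord\epsilon(M|\pi^n\Gamma)\le O(n^2)$. On the other
hand,
\[
\ord\epsilon(\Lambda|\pi^n\Gamma)
=\ord\epsilon(\Lambda|\Gamma)+n\ord\epsilon(\Gamma|\pi\Gamma)=O(n).
\]
Hence $\ord\epsilon(\Lambda|M)\ge-O(n^2)$.

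Let $\Lambda'=\ker\ell_{\mathbf e}$, so that
$\ord\epsilon(\Lambda|\Lambda')=-\ord c$. The lattice
$\varphi^n\Lambda'$ lies between $\pi^{O(n)}\Gamma$ and
$\pi^{-O(n)}\Gamma$. Since $\epsilon$ is multiplicative and commutes
with $\varphi$, we obtain
\[
\frac{Q^n-1}{Q-1}\ord s_{\mathbf e}-Q^n\ord c
=\ord\epsilon(\Lambda|\varphi^n\Lambda')\ge-O(n^2).
\]
Divide by $Q^n$ and let $n$ tend to infinity.
\end{proof}

\begin{lemma}\label{strict}
Suppose that $\varphi\Lambda=\Lambda$ at the special point of $R$, but
not at the generic point. Then $\ord s_{\mathbf e}>0$ for some
$\mathbf e$.
\end{lemma}

\begin{proof}
By Lemma~\ref{estimate} it is enough to make $\ell_{\mathbf e}$ vanish
on the special fibre. All slopes of the special fibre are $0$, and the
generic slopes add up to $0$.

Suppose first that $r_1<0$. Each $f_j$ with $r_j=r_1$ is defined over
$\WW(R)[1/\pi]$. It reduces to a form of slope $r_1$ on the special
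fibre, and so it reduces to zero. Since $\ell_{\mathbf e}$ is a
coefficient of such an $f_j$, any $\mathbf e$ works.

Otherwise all $r_j$ are $0$. Lemma~\ref{integral}, for $N$ and its
dual, shows that horizontal bases are bases of $N_R$. The special fibre
of $\Lambda_R$ is $\varphi$-stable. So we can choose $\mathbf e$ whose
span $\Gamma$ has the same special fibre as $\Lambda$. The two lattices
have the same volume, and $\Lambda\ne\Gamma$ because
$\varphi\Lambda\ne\Lambda$. Thus $\Lambda\not\subset\Gamma$, and
$\ell_{\mathbf e}$ is the coefficient at a monomial $\pi^ie_j$ with
$i<0$. This coefficient vanishes on the special fibre.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{positive}]
We use induction on $d=d(C)$. By (B) we have $d\ge0$, and if $d=0$ then
$C$ is a single basic orbit. That case is Lemma~\ref{points}.

Let $d>0$. By Lemma~\ref{meets} there is a basic point $g_0\in C(k)$.
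We may choose the representative $\tau$ so that
$(\tau\sigma)^a=\sigma^a$ for all sufficiently divisible $a$. For a
basic point $x^{-1}\tau\sigma(x)$, the condition
$\varphi\Lambda=\Lambda$ then says that $xK$ is fixed by $\sigma^a$.
Take $a$ so divisible that this holds at $g_0$, and that the slopes of
$\varphi$ are integers on all of $\cS_\mu$.

Let $\KK$ be an algebraic closure of the function field of
$C\subset G(L)$, and let $g\in C(\KK)$ be the generic point. We have
$\varphi\Lambda\ne\Lambda$ at $g$. Otherwise $g$ would be basic, and
the corresponding $xK$ would be fixed by $\sigma^a$ and so be a
$k$-point. This would give $d=0$.

Let $s$ be the product of the finitely many distinct elements
$\pm s_{\mathbf e}$. By \eqref{iterate}, it is a non-zero element of
$\cL_g^{M}$ for some $M>0$. It is canonically attached to the pair
$(\Lambda,g\sigma)$. So it is invariant under the Galois group of $\KK$
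over the function field, and under $K$. It is therefore an invariant
rational section of $\cL^M$ on $C/K_n$, for some $n$.

A divisorial valuation centred on $C/K_n$ extends to a rank one
valuation of $\KK$ for which $g$ is an $R$-point. To see this, use the
Gauss valuation in the remaining affine coordinates of $C$. So by
Lemma~\ref{estimate}, the section $s$ is regular on the normalization
of $C/K_n$. Now take a divisorial valuation centred at $g_0$. By
Lemmas~\ref{estimate} and~\ref{strict}, $s$ vanishes at some point of
the normalization. Its divisor is thus effective, non-zero and
$K$-stable, and
\[
M\,c_1(\cL)\cap[C]=\sum_i m_i[C_i],
\qquad m_i>0,\quad d(C_i)=d-1,
\]
where the sum is non-empty. The induction hypothesis finishes the
proof.
\end{proof}

\section{Application to $X_\mu(b\sigma)$}\label{App}

Suppose that $X_\mu(b\sigma)\ne\emptyset$, and put
$j=-\pa{2\rho,\lambda_b}$. We first compute
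$H^j_{K,Z_b}(\cS_\mu,\IC_{V_\mu})$.

By \eqref{dim}, (B) and (C), the set $Z_b$ has codimension at least
$\pa{\rho,\mu'-\lambda_b}$ in each stratum $K\pi^{\mu'}K$. In the open
stratum, its components of codimension exactly
$\pa{\rho,\mu-\lambda_b}$ are given by the $C_Y$ with
$Y\in J_b\backslash\Sigma_\mu(b)$. There $\IC_{V_\mu}$ is the constant
sheaf, placed in degree $-\pa{2\rho,\mu}$. So on the open stratum, the
cohomology with supports in $Z_b$ starts in degree $j$, and in that
degree the $C_Y$ form a basis.

Along a smaller stratum $K\pi^{\mu'}K$, the costalks of $\IC_{V_\mu}$
lie in degrees $\ge-\pa{2\rho,\mu'}+2$, by the support condition and
parity vanishing. That stratum therefore contributes only in degrees
$\ge j+2$. It follows that
\begin{equation}\label{local}
H^j_{K,Z_b}(\cS_\mu,\IC_{V_\mu})
=\bigoplus_{Y\in J_b\backslash\Sigma_\mu(b)}\bar{\mathbb Q}_\ell\cdot C_Y .
\end{equation}
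We define $\cl(Y)\in V_\mu$ to be the image of the basis vector $C_Y$.
There is a canonical map from $\IC_{V_\mu}$ to the shifted dualizing
complex of $\cS_\mu$, which is an isomorphism on the open stratum. It
sends $\cl(Y)$ to the fundamental class $[C_Y]\in H_*(\cS_\mu)$.

\begin{proof}[Proof of Theorem~\ref{filtration}]
Given $b$, choose one $\mu$ with $X_\mu(b\sigma)\ne\emptyset$, and
choose $Y\in\Sigma_\mu(b)$. Theorem~\ref{positive} gives $[C_Y]\ne0$,
so $\cl(Y)\ne0$. By Proposition~\ref{weights}, the set $\Xi_{Z_b}$ then
contains some $\chi$ with $\pa{\rho,\chi}=\pa{\rho,\lambda_b}$.
Proposition~\ref{upper} shows that $\chi\in P_b$, and this forces
$\chi=\lambda_b$. Since $\Xi_{Z_b}$ is stable under subtracting simple
coroots, it equals $P_b$. This set does not depend on the $\mu$ that we
chose, so the theorem holds for all $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{basis}]
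By Theorem~\ref{filtration}, the degree $j$ part of $(V_\mu)_{Z_b}$ is
$V_\mu(\lambda_b)$. By \eqref{local}, it is spanned by the $\cl(Y)$.
By \eqref{count}, the number of these vectors is
$\dim V_\mu(\lambda_b)$.
\end{proof}

Note that \eqref{count} was used only in the last sentence. The
spanning statement is independent of it.

\section{Related results}\label{Related}

Theorem~\ref{filtration} gives a non-emptiness criterion for Newton
strata in arbitrary families. Let $S$ be a perfect variety over $k$
carrying a local $G$-shtuka of constant type $\mu$, that is, a map
$S\to[K\pi^\mu K/K]$. Pull-back assigns to each $v\in V_\mu$ a
characteristic class $v(S)\in H^*(S)$. If $v\in V_\mu(\chi)$ for some
$\chi\in P_b$, and if $v(S)\ne0$, then $S$ has a point with Newton
point $\le\nu(b)$. Indeed, $v$ vanishes outside $Z_b$.

Next let $S$ be the special fibre over $k$ of a projective Shimura
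variety of Hodge type, with hyperspecial level at $p>2$. Let $G$ be the
adjoint group at $p$, which need not be split. The perfection of $S$
maps perfectly smoothly to the truncations of $[\cS_\mu/K]$, for a
minuscule $\mu$ \cite[\S7.2]{XZ}. The pull-back map
$V_\mu\to H^*(S)$ is injective; compare \cite{WZ}. This is because
$V_\mu$ is the cohomology ring of a flag variety, and the top power of
the ample Hodge class is not in the kernel. So the cycles $C_Y$ pull
back to $\dim V_\mu(\lambda_b)$ effective cycles, whose supports are
unions of components of the closure of the Newton stratum of $b$. By
Theorem~\ref{basis}, their classes are linearly independent and span
the image of $V_\mu(\lambda_b)$ in the tautological ring.

Earlier work on tautological classes of strata includes the formulas of
Wedhorn and Ziegler \cite{WZ} for Ekedahl-Oort strata, and the study of
the supersingular locus of the Siegel variety by van der Geer and
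Harashita \cite{vdGH}. We have not computed the matrix that expresses
the basis of Theorem~\ref{basis} in terms of Mirkovi\'c-Vilonen cycles.
We also prove no analogue of Theorem~\ref{basis} at Iwahori level.

\begin{thebibliography}{GHKR}\small

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne,
\emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BS]{BS} B.~Bhatt, P.~Scholze, Projectivity of the Witt vector
affine Grassmannian, \emph{Invent. Math.} 209 (2017).

\bibitem[Ch]{Ch} C.-L.~Chai, Newton polygons as lattice points,
\emph{Amer. J. Math.} 122 (2000).

\bibitem[dJ]{dJ} A.~J.~de Jong, Homomorphisms of Barsotti-Tate groups
and crystals in positive characteristic, \emph{Invent. Math.} 134
(1998).

\bibitem[GH]{vdGH} G.~van der Geer, S.~Harashita, The cycle class of
the supersingular locus of principally polarized abelian varieties,
arXiv:2307.14393.

\bibitem[GK]{GK} W.~Goldring, J.-S.~Koskivirta, Strata Hasse
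invariants, Hecke algebras and Galois representations,
\emph{Invent. Math.} 217 (2019).

\bibitem[GHKR]{GHKR} U.~G\"ortz, T.~Haines, R.~Kottwitz, D.~Reuman,
Dimensions of some affine Deligne-Lusztig varieties,
\emph{Ann. Sci. \'Ec. Norm. Sup.} 39 (2006).

\bibitem[Ha]{Ha} P.~Hamacher, The dimension of affine Deligne-Lusztig
varieties in the affine Grassmannian, \emph{Int. Math. Res. Not.}
(2015).

\bibitem[HaV]{HaV} P.~Hamacher, E.~Viehmann, Irreducible components of
minuscule affine Deligne-Lusztig varieties,
\emph{Algebra Number Theory} 12 (2018).

\bibitem[HV1]{HV1} U.~Hartl, E.~Viehmann, The Newton stratification on
deformations of local $G$-shtukas, \emph{J. reine angew. Math.} 656
(2011).

\bibitem[HV2]{HV2} U.~Hartl, E.~Viehmann, Foliations in deformation
spaces of local $G$-shtukas, \emph{Adv. Math.} 229 (2012).

\bibitem[He1]{He1} X.~He, Geometric and homological properties of
affine Deligne-Lusztig varieties, \emph{Ann. of Math.} 179 (2014).

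\bibitem[He2]{He2} X.~He, Hecke algebras and $p$-adic groups,
\emph{Current Developments in Mathematics 2015}.

\bibitem[La]{La} V.~Lafforgue, Chtoucas pour les groupes r\'eductifs et
param\'etrisation de Langlands globale, \emph{J. Amer. Math. Soc.} 31
(2018).

\bibitem[LZ]{LZ} V.~Lafforgue, X.~Zhu, D\'ecomposition au-dessus des
param\`etres de Langlands elliptiques, preprint (2018).

\bibitem[Ni]{Ni} S.~Nie, Irreducible components of affine
Deligne-Lusztig varieties, arXiv:1809.03683.

\bibitem[Ra]{Ra} M.~Rapoport, A guide to the reduction modulo $p$ of
Shimura varieties, \emph{Ast\'erisque} 298 (2005).

\bibitem[RR]{RR} M.~Rapoport, M.~Richartz, On the classification and
specialization of $F$-isocrystals with additional structure,
\emph{Compositio Math.} 103 (1996).

\bibitem[Re]{Re} D.~C.~Reuman, Formulas for the dimensions of some
affine Deligne-Lusztig varieties, arXiv:math/0303146.

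\bibitem[Ta]{Ta} Y.~Takaya, Equidimensionality of affine
Deligne-Lusztig varieties in mixed characteristic, preprint (2022).

\bibitem[Vi]{Vi} E.~Viehmann, The dimension of some affine
Deligne-Lusztig varieties, \emph{Ann. Sci. \'Ec. Norm. Sup.} 39 (2006).

\bibitem[VW]{VW} E.~Viehmann, H.~Wu, Central leaves in loop groups,
\emph{Math. Res. Lett.} 25 (2018).

\bibitem[WZ]{WZ} T.~Wedhorn, P.~Ziegler, Tautological rings of Shimura
varieties and cycle classes of Ekedahl-Oort strata, arXiv:1811.04843.

\bibitem[XZ]{XZ} L.~Xiao, X.~Zhu, Cycles on Shimura varieties via
geometric Satake, arXiv:1707.05700.

\bibitem[ZZ]{ZZ} R.~Zhou, Y.~Zhu, Twisted orbital integrals and
irreducible components of affine Deligne-Lusztig varieties,
arXiv:1811.11159.

\bibitem[Z1]{Z1} X.~Zhu, Affine Grassmannians and the geometric Satake
in mixed characteristic, \emph{Ann. of Math.} 185 (2017).

\bibitem[Z2]{Z2} X.~Zhu, An introduction to affine Grassmannians and
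the geometric Satake equivalence, \emph{IAS/Park City Math. Ser.} 24
(2017).

\bibitem[Z3]{Z3} X.~Zhu, The geometric Satake correspondence for
ramified groups, with an appendix by T.~Richarz and X.~Zhu,
\emph{Ann. Sci. \'Ec. Norm. Sup.} 48 (2015).

\end{thebibliography}

\end{document}
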